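# The Atiyah–Jones map in the metastable range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the homotopy fibre of the Atiyah–Jones map for based $SU(2)$-instantons of charge $k$ over $S^4$. It admits a $([8k/3]+2)$-connected map to the Stiefel manifold $O/O(k)$. This connectivity is exact when $3$ divides $k$, and is within three of the exact value for every $k$.

## 1. Introduction

Let $\mathcal M_k$ be the moduli space of based $SU(2)$-instantons of charge $k$ on $S^4$. Forgetting the self-duality equation gives a map $\vartheta_k:\mathcal M_k\to\Omega^3_kSU(2)$. We identify the components of the loop space by translation and call each of them $\Omega$. Atiyah and Jones [AJ] showed that $\vartheta_k$ is onto in low-dimensional homology, and conjectured that it is an equivalence in a range growing with $k$. Taubes [T] proved the limiting form of this statement, and the conjecture was settled in [BHMM1, BHMM2].

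**Theorem** [Boyer–Hurtubise–Mann–Milgram]. *The map $\vartheta_k$ induces an isomorphism on $\pi_i$ for $i\le[k/2]-2$.*

Kirwan [Ki] and Tian [Ti] treated other classical groups, and Hurtubise–Milgram [HM] and Gasparim [Ga] treated other surfaces. Above the stable range, Boyer and Mann [BoMa] constructed nonzero homology classes, and Kamiyama [Ka] computed the mod $2$ cohomology of $\mathcal M_2$. We know of no description of the homotopy type of $\mathcal M_k$ above the stable range for general $k$.

One constraint was already exploited in [AJ]. The kernels of the coupled Dirac operators form a real bundle of rank $k$ on $\mathcal M_k$, whose stable class is pulled back from the Bott map $\Omega\to\Omega^3_0Sp\simeq BO$. For structure group $Sp(\infty)$, this bundle identifies the moduli space with $BO(k)$ [Sa, BS]. We show that for $SU(2)$ it accounts for the whole difference between $\mathcal M_k$ and $\Omega$ up to dimension $8k/3$. Put
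$$\mathcal N_k=\Omega\times^h_{BO}BO(k),\qquad d(k)=[8k/3]+2 .$$

**Theorem A.** *For every $k>0$, the map $\vartheta_k$ lifts to a $d(k)$-connected map $\mathcal M_k\to\mathcal N_k$. This lift is not $(4\lceil 2k/3\rceil+3)$-connected. In particular, its connectivity is exactly $d(k)$ when $3$ divides $k$.*

A map is $d$-connected if it is bijective on $\pi_i$ for $i<d$ and onto for $i=d$. Thus the homotopy fibre of $\vartheta_k$ has a $d(k)$-connected map to $O/O(k)$, and for $0<i<d(k)$ there is an exact sequence
$$\pi_{i+4}(S^3)\to\pi_i(O/O(k))\to\pi_i(\mathcal M_k)\to\pi_{i+3}(S^3)\to\pi_{i-1}(O/O(k)).$$
For example, $\vartheta_k$ is exactly $k$-connected, and for odd $k$ it becomes exactly $(2k+1)$-connected after inverting $2$. We do not determine the exact connectivity of the lift when $3\nmid k$.

Theorem A comes from a stability theorem for the frame bundle $P_k$ of the Dirac bundle. The inclusions $\iota_k:P_k\to P_{k+1}$ are defined in the next section.

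**Theorem B.** *The map $\iota_k$ is $d(k)$-connected for every $k\ge0$.*

## 2. Outline of proofs

From now on $O(k)$ is the complex orthogonal group of $V=\mathbb C^k$ with its bilinear form $(\ ,\ )$. Dimensions of varieties are complex dimensions. By the ADHM construction [D, BS], we may take $P_k$ to be the smooth variety of quadruples $(B_1,B_2,u,v)$, with $B_i$ symmetric matrices and $u,v\in V$, which satisfy
$$[B_1,B_2]=uv^T-vu^T\tag{2.1}$$
and are *regular*: no common eigenvector of $B_1,B_2$ is orthogonal to both $u$ and $v$. The group $O(k)$ acts freely, and the quotient $\mathcal M_k$ has dimension $4k$. The associated bundle, also written $V$, is the complexified Dirac bundle.

The points of $P_{k+1}$ with $u=(c,0)$, where $c\ne0$, are exactly
$$B_1=\begin{pmatrix}b_1&-u'^T\\-u'&B_1'\end{pmatrix},\quad B_2=\begin{pmatrix}b_2&v'^T\\v'&B_2'\end{pmatrix},\quad v=\Big(v_0,\ \frac{(b_2-B_2')u'+(b_1-B_1')v'}{c}\Big),\tag{2.2}$$
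with $(B_1',B_2',u',v')\in P_k$ and $b_1,b_2,v_0\in\mathbb C$. Define $\iota_k$ by $c=1$ and $b_1=b_2=v_0=0$. A similar embedding for unitary ADHM data appears in [BP].

So the fibre of $u:P_k\to V$ over a nonisotropic vector is equivalent to $P_{k-1}$. We study the other fibres with the function
$$f=(u,B_2u).$$

**Proposition 2.1.**

(a) *On $\mathcal M_k$ we have $\vartheta_{k+1}\iota_k\simeq\vartheta_k$.*

(b) *The map $u:P_k\to V$ is a submersion.*

(c) *Let $\Phi$ be its fibre over a nonzero isotropic vector, and let $\Phi^+=\Phi\cap\{\operatorname{Re}f>0\}$. There is a homotopy equivalence $P_{k-2}\simeq\Phi^+$ under which the inclusion in $P_k$ is homotopic to $\iota_{k-1}\iota_{k-2}$.*

Fix a prime $p$ and put $\mathbb F=\mathbb Z/p$. The letter $\Lambda$ denotes either $\mathbb F$ or, for odd $p$, its twist by $\det V$. Both are pulled back from $\Omega$. In the twisted case $H_*(\Omega;\Lambda)=0$, because $\Omega$ is an $H$-space. In $\mathcal M_k$ define
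$$\mathcal G_k=\{u=0\},\qquad Q_k=\{u\ne0,\ (u,u)=0\},\qquad Q_k^+=Q_k\cap\{\operatorname{Re}f>0\}.$$
Write $c(X,A)$ for the least degree in which $H_*(X,A;\mathbb F)$ is nonzero.

**Theorem C.** *$H_i(\Omega,\mathcal G_k;\Lambda)=0$ for $i\le k$.*

**Theorem D.** *$H_i(Q_k,Q_k^+;\Lambda)=0$ for $i<8k/3-3$.*

**Theorem E.** *$c(P_k,P_{k-1})-k\to\infty$ as $k\to\infty$.*

These are proved in §§4–6. We now deduce Theorem B and the first assertion of Theorem A. The second assertion is proved in §7.

The variety $P_N/O(k)$ is the bundle of orthonormal $(N-k)$-frames of $V$ over $\mathcal M_N$. By the theorem of Boyer, Hurtubise, Mann and Milgram, it maps to $\mathcal N_k$ with connectivity tending to infinity with $N$. By Proposition 2.1(a), for large $N$ the composite
$$\mathcal M_k=P_k/O(k)\to P_N/O(k)\to\mathcal N_k$$
lifts $\vartheta_k$. This is the lift in Theorem A.

Suppose that a group whose components are distinguished by $\det=\pm1$ acts on a pair $(X,A)$. Then $c(X,A)$ is the least degree in which the Borel homology is nonzero for some choice of $\Lambda$. This follows from the Serre spectral sequence, since a nonzero $\mathbb F[\mathbb Z/2]$-module has a trivial or a sign quotient.

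Let $P_\infty=\bigcup P_k$ and $n_k=c(P_\infty,P_k)$. Since $\mathcal N_k\to\Omega$ is $k$-connected, Theorems C and D give
$$c(P_\infty,u^{-1}(0))\ge k,\qquad c(\Phi,\Phi^+)\ge 8k/3-3.$$

For $k\ge2$, divide $V$ into the nonisotropic vectors, the nonzero isotropic vectors, and $0$. These strata have real codimensions $0$, $2$ and $2k$. By Proposition 2.1(b), we can apply their equivariant Thom–Gysin sequences to $(u,\mathrm{incl}):P_k\to V\times P_\infty$. Solving for the middle stratum gives
$$c(P_\infty,\Phi)+2\ge\min(n_k,\ n_{k-1}+1,\ 3k-1).$$
Proposition 2.1(c) now yields
$$n_{k-2}\ge\min(n_k-2,\ n_{k-1}-1,\ 8k/3-3).$$
In terms of $e_k=n_k-k$, this says
$$e_k\ge\min\big(e_{k+2},\ e_{k+1},\ (5k+7)/3\big).$$
By Theorem E, $e_k\to\infty$. Iterating the inequality gives $n_k\ge(8k+7)/3$, that is, $n_k>d(k)$.

This holds for every $p$, so $H_i(P_N,P_k;\mathbb Z)=0$ for $i\le d(k)$ and $N>k$. In particular $P_k$ is connected and $H_1(P_k)=0$. For $k>0$ we have $\pi_1(\mathcal M_k)=\mathbb Z/2$ [Hu], so $\pi_1(P_k)$ is a quotient of $\pi_1(SO(k))$ and is therefore trivial. The relative Hurewicz theorem completes the deduction.

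## 3. Geometric preliminaries

### Factorization

By [D, A, Hu], $\mathcal M_k$ is the space of holomorphic $SL_2$-bundles $E$ on $\mathbb P^1\times\mathbb P^1$ with $c_2=k$, framed along $\partial=\{z=\infty\}\cup\{t=\infty\}$. The map $\vartheta_k$ takes $E$ to its underlying topological bundle. Here $V=H^1(E(-1,-1))$, the form is Serre duality, and $B_1$ is multiplication by $z$. The eigenvalues of $B_1$ are the positions of the jumping lines $\{z\}\times\mathbb P^1$.

Over $\mathbb C\times\mathbb P^1$, the bundle is the cohomology of the monad
$$V(-1)\xrightarrow{(B_1-z,\ B_2-t,\ J)}V(-1)\oplus V\oplus\mathbb C^2\xrightarrow{(t-B_2,\ B_1-z,\ I)}V,\tag{3.1}$$
where $I(a,b)=au+bv$ and $Jx=(-(v,x),(u,x))$.

For $U\subset\mathbb C$ open, let $\mathcal M_k(U)$ be the locus where the spectrum of $B_1$ lies in $U$. We use the same notation for subspaces of $\mathcal M_k$. A splitting of the spectrum splits $V$ orthogonally, and (2.1) determines the off-diagonal block of $B_2$. Hence
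$$\mathcal M_k(U_1\sqcup U_2)=\coprod_{k_1+k_2=k}\mathcal M_{k_1}(U_1)\times\mathcal M_{k_2}(U_2).$$

Cancelling the invertible block of $B_1-z$ in (3.1) shows that this product glues bundles along their canonical trivializations away from the jumping lines. Thus $\vartheta$ carries the product for disjoint discs to the loop sum. The fibres of the spectrum map $\mathcal M_k\to SP^k(\mathbb C)$ have dimension $3k$ [Hu].

We use three group actions that fix $B_1$. Let $h$ be holomorphic near the spectrum, and invertible in (3.4). Let $a,b$ denote $B_1$ acting on the two factors of $V\otimes V=\operatorname{End}V$. The actions are
$$B_2\mapsto B_2+h(B_1);\tag{3.2}$$
$$u\mapsto u+h(B_1)v,\qquad B_2\mapsto B_2+\tfrac{h(a)-h(b)}{a-b}\,v\otimes v;\tag{3.3}$$
$$(u,v)\mapsto(h(B_1)u,\,h(B_1)^{-1}v),\qquad B_2\mapsto B_2+S+S^T,\quad S=\tfrac{h(a)/h(b)-1}{a-b}\,u\otimes v.\tag{3.4}$$
Each preserves (2.1) and regularity.

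### Proof of Proposition 2.1

(a) In (2.2), deform the parameters to $c=b_1=R$ and $b_2=v_0=0$. On a compact subset of $P_k$ and for large $R$, the matrix $B_1$ has a simple eigenvalue near $R$, with eigenvector $(1,-u'/R+O(R^{-2}))$. The corresponding factor stays in a contractible subset of $\mathcal M_1$. The other factor tends to $(B_1',B_2',u',v')$. Since $\mathcal M_k$ has finite homotopy type, this proves (a).

(b) If $u$ is not a submersion at some point, there is a nonzero skew matrix $X$ that commutes with $B_1,B_2$ and satisfies $Xu=0$.

If $u=0$, the $B_i$ commute and $v$ is cyclic for them. Then $X$ is a polynomial in the $B_i$, so it is symmetric, a contradiction.

If $u\ne0$, the image of $X$ is invariant and orthogonal to $u$. On it $[B_1,B_2]$ is the map $x\mapsto(v,x)u$, of rank at most one. Two matrices with such a commutator have a common eigenvector $x$ [Gu]. Then $(v,x)=0$, contrary to regularity.

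(c) Fix the values of $u$ and $u_1=B_2u$, and suppose that they span a nondegenerate plane $W$. Let primes denote projection to $V'=W^\perp$. Choose $w\in W$ with $(w,u)=0$ and $(w,u_1)=1$, and put $a=(B_2u_1)'$ and $b=(B_1w)'$. For $x\in V'$ we have $B_2x=B_2'x+(a,x)w$.

Equation (2.1) is solvable for $v$ exactly when the form $\omega(x,y)=(B_1x,B_2y)-(B_2x,B_1y)$ vanishes on $u^\perp=\mathbb Cw\oplus V'$. The solution is then unique modulo $u$. Vanishing on $V'$ is equation (2.1) for $(B_1',B_2',a,b)$.

Let $w_1$ be the component of $B_2w$ in $W$. Since $(w_1,u)=1$, the vectors $w,w_1$ form a basis of $W$. The remaining condition is
$$(B_1w_1)'=B_2'b+(w,B_1w)a-B_1'(B_2w)',$$
in which $(B_2w)'$ is a multiple of $a$. It determines the rest of the off-diagonal block of $B_1$. These formulas also show that the two quadruples have the same eigenvectors violating regularity.

Five parameters remain free. So $(u,B_2u)$ is a fibre bundle with fibre $P_{k-2}\times\mathbb C^5$ over the connected space of nondegenerate pairs. Over an orthonormal pair, (2.2) identifies the inclusion of the fibre with $\iota_{k-1}\iota_{k-2}$, up to the action of the connected group $SL_2$ on $(u',v')$. For $u$ nonzero and isotropic, the vectors $u_1$ with $\operatorname{Re}(u,u_1)>0$ form a convex set and give nondegenerate pairs. This proves (c). ∎

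### The Serre construction

Let $q(z)$ be monic of degree $j\ge0$. Consider pairs $(E,s)$, where $s$ is a section of $E(j,0)$ with isolated zeros and $s|_\partial=(q,0)$.

**Lemma 3.1.** *Such a pair is determined, up to unique isomorphism, by its framed germs at the zeros of $s$. These germs may be prescribed arbitrarily, subject to the boundary condition. The zero scheme has length $c_2(E)$.*

*Proof.* Away from the zeros, framed local models exist and are locally isomorphic. The automorphisms of any local model are the maps $1+c\,s\otimes s$, with $c$ a section of $\mathcal O(-2j-1,-1)$. This sheaf has no cohomology in any degree, so the models glue uniquely. Finally, $c_2(E(j,0))=c_2(E)$. ∎

The section is determined by its restrictions to the nonjumping lines. In (3.1) it must therefore be
$$s=\big(0,\ q(z)(z-B_1)^{-1}u,\ (q(z),0)\big).\tag{3.5}$$
This is holomorphic with isolated zeros exactly when $q$ is the minimal polynomial of $B_1$ on $u$.

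At a point of $\mathbb C^2$, a germ is classified by its zero scheme $Z$ and its Grothendieck residue, which is a generator of the dualizing module of $Z$. Taking $q=1$, we identify $\mathcal G_k$ with the space of local complete intersections of length $k$ in $\mathbb C^2$ equipped with such a generator. It is smooth of dimension $3k$. The punctual Hilbert scheme of length $m$ has dimension $m-1$ [Br], so the fibres of $\mathcal G_k\to SP^k(\mathbb C)$ have dimension $2k$.

### Cohomology with a potential

For a regular function $f$ on a variety $X$, put
$$H_f^*(X;\mathcal L)=H_c^*(\{\operatorname{Re}f\le0\};\mathcal L).$$
This is the usual topological substitute for an exponential sum; compare [KS]. If $X$ is smooth of dimension $n$, Poincaré duality gives
$$H_f^{2n-i}(X;\Lambda)=H_i(X,\{\operatorname{Re}f>0\};\Lambda).$$
We write $\operatorname{Res}$ for the sum of the finite residues of a rational function.

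**Lemma 3.2.** *Let $\mathcal L$ be a local system on $X$.*

(a) *If $\mathbb C$ acts on $X$ with $f(c\cdot x)=f(x)+c\,m(x)$, and $m$ is nowhere zero, then $H_f^*(X;\mathcal L)=0$.*

(b) *Let $q$ have degree $j$. Let the units of $\mathbb C[z]/q^n$ act on $X$, and let $g:X\to\mathbb C[z]/q$ be equivariant. Suppose that $\gcd(g,q)$ is a fixed polynomial of degree $c$, and that $f-\operatorname{Res}(g/q)$ is invariant. Then $H_f^m(X;\mathcal L)=0$ for $m>2\dim X-(j-c)$. If $g/q$ has a multiple pole, all these groups vanish.*

*Proof.* In (a), $X\cong f^{-1}(0)\times\mathbb C$, and a closed half-plane has no compactly supported cohomology.

In (b), suppose first that $g/q$ has a pole of order $e\ge2$ at $z_0$. Apply (a) to the one-parameter group of units equal to $\exp(\lambda(z-z_0)^{e-1})$ at $z_0$ and to $1$ at the other roots.

Otherwise the residues give a splitting $X\cong X'\times(\mathbb C^*)^{j-c}$. Fix a point of $X'$ and the arguments of the residues. Then $\operatorname{Re}f\le0$ is an affine inequality on an open orthant. Its solution set has no compactly supported cohomology unless it is the whole orthant. The set of arguments for which that happens is either empty or the cube $[\pi/2,3\pi/2]^{j-c}$. So each fibre over $X'$ contributes only in degree $j-c$. ∎

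## 4. Proof of Theorem C

We first prove a stability lemma by Segal's method [Se]. Let $U$ be the complement of a finite set in $\mathbb C$. Obtain $U'$ from $U$ by deleting a small closed disc about one puncture, possibly $\infty$. *Stabilization* is multiplication by a fixed element of charge one located inside that disc.

**Lemma 4.1.** *Let $\mathcal X$ be $\mathcal M$ or $\mathcal G$. The inclusion $\mathcal X_n(U')\subset\mathcal X_n(U)$ is a homology equivalence, and stabilization satisfies*
$$H_i(\mathcal X_n(U),\mathcal X_{n-1}(U');\Lambda)=0\qquad(i<n).$$
*For twisted $\Lambda$, the groups $H_i(\mathcal X_n(U);\Lambda)$ themselves vanish for $i<n$.*

*Proof.* We use Poincaré duality and compute with compact supports. By factorization, the spectrum map is a bundle over each stratum of $SP^n$ with fixed multiplicities. These strata are configuration spaces, on which $U'\subset U$ induces homotopy equivalences. This gives the first assertion.

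The spaces $\mathcal M_1\simeq\mathbb{RP}^3$ and $\mathcal G_1\simeq S^1$ have no twisted homology. So in the twisted case only divisors without simple points contribute. They have real codimension at least $n$, which proves the lemma in that case.

Now let $\Lambda=\mathbb F$. Let $\bar R_n(U)$ be the space of pairs $(\chi,\phi)$, where $\chi$ is monic of degree $n$ with roots in $U$ and $\phi$ is a linear form on $\mathbb C[z]/\chi$. Call a root *bad* if the bilinear form $\phi(xy)$ is degenerate there. Let $R_n(U)$ be the locus with no bad roots.

In $\mathcal X_n(U)$, call an eigenvalue *bad* if $v$ is not cyclic for $B_1$ on its generalized eigenspace. The locus with no bad eigenvalues is a vector bundle over $R_n(U)$. Indeed, a cyclic triple $(V,B_1,v)$ is equivalent to $(\chi,\phi)$, and (2.1) is then a linear system of constant rank in the remaining variables.

In either space, thicken stabilization to an open embedding by letting the added element vary in a ball. Stratify by the multiplicities of the bad roots, and let $m$ be their sum. A stratum fibres over the variety of its bad parts. Up to a vector bundle, the fibre is $R_{n-m}(U-\{\text{bad roots}\})$. As in the first paragraph, we may confine the bad roots to $U'$. Consequently, if $R_{n-m}$ satisfies the lemma for all $U$, a stratum of codimension $c$ contributes to the relative homology only in degrees at least $2c+n-m$.

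The space $\bar R_n(U)\simeq SP^n(U)$ satisfies the lemma, since its homology is $\bigoplus_{i\le n}\bigwedge^iH_1(U)$. Its strata have $c\ge m$. By induction on $n$, its open stratum $R_n(U)$ satisfies the lemma too.

In $\mathcal X_n(U)$, a bad eigenvalue of multiplicity $a$ has codimension at least $\max(1,a-1)$. Hence $2c\ge m$, and the lemma follows. ∎

This proves Theorem C for twisted coefficients. For constant coefficients it remains to show that
$$\operatorname{colim}_nH_*(\mathcal G_n)\to H_*(\Omega)\tag{4.1}$$
is bijective.

Regard instantons as bundles on $\mathbb P^2$ framed on the line at infinity. Let $K\to\mathcal M_n$ be a map from a finite complex. For large $e$, the sections $s$ of $E(e)$ that restrict to $(z^e,t^e)$ at infinity form an affine bundle over $K$. Taking zero schemes with their residues gives a map
$$\varphi:K\to\mathcal G_{n+e^2},$$
well defined up to homotopy.

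Over $\mathbb C^2$, the bundle $\varphi(E)$ with its section is isomorphic to $(E,s)$. A partition of unity gives such topological isomorphisms continuously over $K$. Near infinity the two framings differ by an $SL_2$-valued function whose first column is asymptotic to $(z^e,t^e)$. The first column determines this function up to contractible choice. Thus $\vartheta\varphi$ is homotopic to a translate of $\vartheta$. Since $\operatorname{colim}H_*(\mathcal M_n)=H_*(\Omega)$, the map (4.1) is onto.

Suppose next that $K$ maps into $\mathcal G_n$, and let $s_0$ be the canonical section. Choose a section $s_1$ of $E(e)$ restricting to $(0,t^e)$, and take $s=(z-R)^es_0+s_1$.

As $R\to\infty$, the section $(-R)^{-e}s$ tends to $s_0$ on compact sets. So $n$ of its zeros, with rescaled residues, converge to the original family. In the coordinates $(\tilde z,\tilde t)=(z/R,t/R)$ and the canonical trivialization for large $z$, the section $R^{-e}s$ tends to $((\tilde z-1)^e,\tilde t^e)$ near $(1,0)$, uniformly on $K$. So the other $e^2$ zeros form a distant null-homotopic family. Therefore $\varphi$ is homotopic to an iterated stabilization.

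A class in the kernel of (4.1) dies in some $\mathcal M_n$. Applying $\varphi$ to a null-homology shows that it dies under stabilization. This proves Theorem C. ∎

## 5. Proof of Theorem D

Let $\mathcal Z_k\subset\mathcal M_k$ be the locus where $(u,B_1^iu)=0$ for all $i\ge0$. The flow (3.2) with $h=cz^i$ adds $c\,(u,B_1^iu)$ to $f$. Stratifying by the first nonzero moment and using Lemma 3.2(a), we obtain
$$H_f^*(Q_k;\Lambda)=H_f^*(\mathcal Z_k-\mathcal G_k;\Lambda).\tag{5.1}$$
We first obtain a bound of slope $5/2$ from the geometry of $\mathcal Z_k$. We then improve it to $8/3$ using homology operations.

### Jets at infinity

Let $Y_q\subset\mathcal Z_k$ be the locus where $u$ has minimal polynomial $q$, of degree $j$. The space $\mathbb C[B_1]u$ is isotropic, so $r=k-2j\ge0$.

**Proposition 5.1.** *The variety $Y_q$ is smooth of dimension $3k-j$.*

(a) *If $j\ge1$, then $H_f^m(Y_q;\Lambda)=0$ for $m>2\dim Y_q-j-r$.*

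(b) *The locus in $Y_{z^j}$ where $B_1$ is nilpotent has dimension at most $3k-j-r$. If $(j,r)=(2,0)$, its groups $H_f^*$ vanish.*

*Proof.* The case $j=0$ was treated in §3, so let $j\ge1$. Put $\tau=1/t$. Trivialize $E$ near $\tau=0$ by eliminating the middle component in (3.1). The section (3.5) becomes a pair $(F,G)$ with $F\equiv q$ modulo $\tau$ and
$$G=q(z)\,\big(u,(t-B_2)^{-1}(z-B_1)^{-1}u\big).$$
Thus $E\in\mathcal Z_k$ exactly when $G=\tau^2H$ for some $H$. In that case $f=\operatorname{Res}(g/q)$, where $g=H(z,0)$.

Fix $n\gg k$ and put $R=\mathbb C[z,\tau]/(q^n,\tau^n)$. Let $\mathcal J$ be the affine space of pairs $(F,\tau^2H)$ in $R^2$ with $F\equiv q$ modulo $\tau$. Let $\hat Y\to Y_q$ be the bundle of trivializations of $E$ over $R$ that extend the framing and put $s$ in this form. Its structure group is unipotent. The formula for $f$ holds in each such trivialization, so $f$ factors through the jet map $\pi:\hat Y\to\mathcal J$.

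*Smoothness.* Let $\mathcal I$ be the ideal of $\partial\cup\operatorname{Spec}R$. The obstructions to deforming $(E,s)$ with a prescribed jet lie in $\mathbb H^2$ of the complex
$$\mathcal I\otimes\big[\operatorname{ad}E\xrightarrow{\,s\,}E(j,0)\big].$$
Its cokernel has finite support. Its kernel agrees with $\mathcal O(-2j-1,-1)$ off a finite set. So $\mathbb H^2=0$, and $\pi$ is smooth. By Riemann–Roch the pairs $(E,s)$ depend on $3k$ parameters. The condition on $G$ cuts out $Y_q$ transversally in codimension $j$.

*Fibres.* For $\ell\le r$, let $\mathcal J_\ell$ be the locus where the ideal $(F,H)$ has colength $\ell$. Let $\mathcal J_{r+1}$ be the rest of $\mathcal J$. The zeros of $s$ on $\tau=0$ have total length $2j+\ell$, so $\pi$ misses $\mathcal J_{r+1}$. For $\ell\le r$, the remaining zeros define a map
$$\pi^{-1}(\mathcal J_\ell)\to\mathcal J_\ell\times\mathcal G_{r-\ell}.\tag{5.2}$$

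Two germs with the same jet differ by elements of $\tau(F,G)^2$. They are therefore related by a matrix congruent to $1$ modulo $\tau(F,G)$. Its determinant can be made $1$ by adding multiples of $\tau(G,-F)$ to its rows. So the jet determines the framed germ.

By Lemma 3.1, the map (5.2) is onto, and its fibres are torsors under unipotent stabilizers. It is smooth, by the deformation argument above with jets prescribed at all zeros. Each fibre of $\pi$ over $\mathcal J_\ell$ is thus equivalent to $\mathcal G_{r-\ell}$. Confining the finite zeros to a disc that avoids the roots of $q$ shows that the map of this fibre to $\Omega$ is a translate of $\vartheta$.

*Codimension.* We claim that the pairs $(F,H)$ of colength at least $\ell$ have codimension at least $\ell$. This condition depends on a finite jet, so we may work with formal germs. We induct on $\ell$, for all $q$ at once.

The condition that $\gcd(g,q)$ be a given factor $h$ of degree $c$ has codimension $c$. We may assume $0<c<\ell$. For fixed $g$, a matrix of determinant one depending only on $z$ carries $(q,g)$ to $(h,0)$. It carries the pairs $(F,H)$ affinely and bijectively to the pairs $(F',\tau H')$ with $F'\equiv h$ modulo $\tau$. The colength of $(F',H')$ is smaller by $c$, and the claim follows.

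*Proof of* (b). The jumping lines are the lines through the zeros of $s$. So nilpotence of $B_1$ has codimension $r-\ell$ in $\mathcal G_{r-\ell}$. Together with (5.2) and the claim, this gives the dimension bound. If $(j,r)=(2,0)$, then $g/z^2$ has a double pole on $\mathcal J_0$, and Lemma 3.2(b) applies, with the units acting on $H$.

*Proof of* (a). The part of $\mathcal J_\ell$ where $\gcd(g,q)$ has degree $c$ has codimension at least $\max(\ell,c)$. By Lemma 3.2(b), every local system $\mathcal L$ satisfies
$$H_f^m(\mathcal J_\ell;\mathcal L)=0\qquad(m>2\dim\mathcal J-j-\ell).\tag{5.3}$$

Let $e$ be the relative dimension of $\pi$. Cup product with classes from $\Omega$, followed by the trace of $\pi$, defines a map to a constant complex,
$$R\pi_!\Lambda[2e]\to\bigoplus_{i\le k}H_i(\Omega;\Lambda)[i].$$
On stalks it is $\vartheta_*$ in these degrees. Let $\mathcal K$ be its cone. By (5.2), the cohomology sheaves of $\mathcal K$ are locally constant on each $\mathcal J_\ell$. By Theorem C they vanish there in degrees greater than $-(r+1-\ell)$. This also holds for $\ell=r+1$.

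Now (5.3) gives $H_f^m(\mathcal J;\mathcal K)=0$ for $m>2\dim\mathcal J-j-r-1$. The constant complex contributes nothing, since $f$ is a nonconstant linear function on $\mathcal J$. This proves (a). ∎

### Homology operations

Let $\mathsf A_k$ be the complex computing $H_f^*(\mathcal Z_k;\Lambda)$, graded so that $H_\delta(\mathsf A_k)=H_f^{6k-\delta}(\mathcal Z_k;\Lambda)$. Define $\mathsf G_k$ and $\mathsf K_k$ in the same way from $\mathcal G_k$ and $\mathcal Z_k-\mathcal G_k$. Summing over $k$ gives a triangle
$$\mathsf K\to\mathsf A\to\mathsf G,$$
with $H_*(\mathsf G_k)=H_*(\mathcal G_k;\Lambda)$. Letting $q$ vary in Proposition 5.1(a), and using $j+r\ge k/2$, we get
$$H_\delta(\mathsf K_k)=0\qquad(\delta<k/2).\tag{5.4}$$

Define the *excess* of a class of bidegree $(k,\delta)$ to be $\varepsilon=\delta-2k/3$. By (5.1),
$$H_i(Q_k,Q_k^+;\Lambda)=H_{i+2-2k}(\mathsf K_k).$$
So Theorem D asserts that every nonzero class in $H_*(\mathsf K)$ has excess at least $-1$. Our use of free $E_2$-algebras and their quotients follows Galatius, Kupers and Randal-Williams [GKR].

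The spaces $\mathcal Z_k$ factorize, because $(u,(z-B_1)^{-1}u)$ vanishes exactly when all its principal parts vanish. Moreover $f$ is additive on them. Indeed, the off-diagonal block of $B_2$ is $(a-b)^{-1}(u_1\otimes v_2-v_1\otimes u_2)$ in the notation of §3, and it pairs to zero with $u_1\otimes u_2$.

Restriction from $\{\operatorname{Re}(f_1+f_2)\le0\}$ to $\{\operatorname{Re}f_1\le0,\ \operatorname{Re}f_2\le0\}$ is an isomorphism on $H_c^*$. To see this, rescale the $f_i$ by (3.4) with constant $h$. This exhibits each of the two parts of the complement as a product with a half-open interval.

The complexes attached to the spaces $\mathcal Z_k(U)$ are therefore multiplicative for disjoint unions of discs. As in Lemma 4.1, inclusions of discs induce equivalences. By [L, §5.4.5], $\mathsf A$ is an $E_2$-algebra, $\mathsf A\to\mathsf G$ is a map of such algebras, and $\mathsf K$ is an $\mathsf A$-bimodule. In the twisted case the sign rule uses the parity of $\delta+k$.

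Filter $\mathcal Z_k$ by $k$ minus the number of distinct eigenvalues. The strata are configuration spaces labelled by the loci $\mathcal Z_m^0$ where $B_1$ is nilpotent. So the associated graded of $\mathsf A$ is the free $E_2$-algebra on the groups
$$W_{m,\delta}=H_f^{6m-2-\delta}(\mathcal Z_m^0;\Lambda).$$

By Proposition 5.1(b), the stratum with $m=2j+r$ contributes to $W$ only for $\delta\ge2(j+r-1)$. This is at least $2m/3$ unless $(j,r)$ is $(0,1)$, $(1,0)$ or $(2,0)$. These three cases are as follows.

- The stratum $(2,0)$ contributes nothing.
- The stratum $(0,1)$ gives the homology of $\mathcal G_1$. For constant coefficients this has classes $\sigma$ and $\kappa$, of bidegrees $(1,0)$ and $(1,1)$. For twisted coefficients it is zero.
- For $(1,0)$, solving (2.1) gives $\mathcal Z_2-\mathcal G_2\cong\mathbb C^*\times\mathbb C^5$, with $f$ the first coordinate. This contributes one class $y\in H_1(\mathsf K_2)$.

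By Cohen's theorem [C], the homology of a free $E_2$-algebra is a free graded-commutative algebra. Its generators are obtained from iterated brackets by applying the top operation $\xi$ and, for odd $p$, the operation $\zeta$. For odd $p$ these operations apply only to odd classes.

The quantity $\varepsilon+1$ is additive under brackets. The operation $\xi$ multiplies it by $p$, and $\zeta$ multiplies it by $p$ and subtracts $1$. It equals $1/3$ on $\sigma$, equals $2/3$ on $y$, and is at least $1$ on the rest of $W$. Hence the only possible generators of negative excess are
$$\sigma,\qquad y,\qquad \xi\sigma\ \ (p=2),\qquad[\sigma,\sigma]\ \ (p\text{ odd}).\tag{5.5}$$

**Lemma 5.2.** *If $p=2$, then $W_{2,1}=0$, and $(\xi\sigma)^3$ is divisible by $\sigma$ in $H_*(\mathsf A)$.*

*Proof.* Let $e_1,e_2$ be isotropic vectors with $(e_1,e_2)=1$. Consider the solutions
$$B_1=e_1e_1^T+b\,e_2e_2^T,\qquad B_2=\lambda\,e_2e_2^T,\qquad u=\lambda e_1,\qquad v=e_2.$$
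They lie in $\mathcal Z_2$ exactly when $b\lambda=0$, and they have $f=\lambda^3$. Near $b=\lambda=0$, the space $\mathcal Z_2$ is the product of this cross with a five-dimensional ball. The ball is swept out by translations of $B_1$ and by (3.2) and (3.4), which change $f$ only by a unit.

The coboundary of the top compactly supported class of the ball is the sum of the two linking circles. The $\lambda$-circle represents $3y$. The $b$-circle interchanges two distinct eigenvalues, so it represents $\xi\sigma$ modulo $\sigma\kappa$. Thus $y\equiv\xi\sigma$ modulo $\sigma$ in $H_*(\mathsf A)$. The same computation in $\mathcal Z_2^0$, where $b=0$, shows that $y$ vanishes in $W_{2,1}$.

By (5.4), $H_1(\mathsf K_3)=0$, so $y\sigma=0$. The Cartan formula of [C] gives
$$0=\xi(y\sigma)=y^2\,\xi\sigma+\sigma^2\,\xi y+y[y,\sigma]\sigma.$$
Hence $(\xi\sigma)^3\equiv0$ modulo $\sigma$. ∎

We can now bound the excess in $H_*(\mathsf K)$. For twisted coefficients, the only possible generator in (5.5) is $y$, and it is exterior. So $\mathsf A$ has homology only in excess at least $-1/3$. By Lemma 4.1, $H_\delta(\mathsf G_k)=0$ for $\delta<k$. The bound for $\mathsf K$ follows.

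For constant coefficients, write $M/x$ for the cone of multiplication by $x$. Suppose that $x$ has negative excess and acts locally nilpotently on $H_*(M)$. Any nonzero class of excess $\varepsilon$ then has a nonzero multiple killed by $x$. That multiple produces a nonzero class in $H_*(M/x)$ of excess at most $\varepsilon+\varepsilon(x)+1$, whose charge is at least that of $x$.

Suppose that $H_*(\mathsf K)$ has a class of excess less than $-1$. By (5.4), $\sigma$ acts locally nilpotently on $H_*(\mathsf K)$. So $\mathsf K/\sigma$ has a class of positive charge and excess less than $-2/3$.

*Odd $p$.* The generators $y$ and $[\sigma,\sigma]$ are exterior, each of excess $-1/3$. The filtration shows that $\mathsf A/\sigma$ has homology only in excess at least $-2/3$. By Lemma 4.1, $\mathsf G/\sigma$ has homology only for $\delta\ge k$. Since $k-1\ge2k/3-2/3$ for $k\ge1$, the triangle gives a contradiction.

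*The prime $2$.* Form the quotient by $\sigma$ on the right, and let $\xi\sigma$ act on the left. By Lemma 5.2 it acts locally nilpotently on $H_*(\mathsf K/\sigma)$. So $\mathsf K/(\sigma,\xi\sigma)$ has a class of negative excess and charge $k\ge3$.

On the other hand, $\sigma$ and $\xi\sigma$ have filtration zero and are polynomial generators of the associated graded. By Lemma 5.2, all its other generators have nonnegative excess. So $\mathsf A/(\sigma,\xi\sigma)$ has no homology of negative excess. The complex $\mathsf G/(\sigma,\xi\sigma)$ has homology only for $\delta\ge k$. Since $k-1\ge2k/3$ for $k\ge3$, we again have a contradiction. This proves Theorem D. ∎

## 6. Proof of Theorem E

Let $\mathbb V$ be the total space of $V$ over $\mathcal M_k$, with tautological vector $w$. Put $x=w-u$ and
$$\psi=(u,u)-(w,w)=-(x,x)-2(u,x).$$

**Proposition 6.1.** *For each $\delta$ and all sufficiently large $k$, we have $H_\psi^m(\{x\ne0\};\Lambda)=0$ for $m\ge8k-\delta$.*

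We first deduce Theorem E. Choose a real form $V_{\mathbb R}$ of the bundle $V$, and put $\mathcal M_k^+=\{\operatorname{Re}(u,u)>0\}$. The projection $w\mapsto\operatorname{Re}w$ maps $\{\operatorname{Re}\psi\le0\}$ properly, with closed balls as fibres, onto
$$\{a\in V_{\mathbb R}:|a|^2\ge\operatorname{Re}(u,u)\}.$$
Over $\mathcal M_k^+$ the fibres of this set have no compactly supported cohomology. Elsewhere they are the whole of $V_{\mathbb R}$.

By Poincaré duality and the Thom isomorphism, restriction from $\mathbb V$ to $\{w=u\}$ in degree $8k-i$ is therefore the map
$$(\operatorname{Re}u)_*:H_{k+i}(\mathcal M_k,\mathcal M_k^+)\to H_{k+i}(V_{\mathbb R},V_{\mathbb R}-0),$$
with coefficients $\Lambda\otimes\det$. By Proposition 6.1, it is bijective for $i\le\delta$.

By (2.2), the map $\operatorname{Re}u:\mathcal M_k^+\to V_{\mathbb R}-0$ is equivalent to $P_{k-1}/O(k-1)\to P_k/O(k-1)$. Its relative homology thus vanishes below degree $k+\delta$ for every $\Lambda$. Hence $c(P_k,P_{k-1})\ge k+\delta$, which is Theorem E.

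*Proof of Proposition 6.1.* Let $X_q\subset\mathbb V$ be the locus where $x$ has minimal polynomial $q$, of degree $j\ge1$. Put $C_N=\{q^N=0\}\times\mathbb P^1$. Twists on $C_N$ refer to the second factor.

*Step 1: local description.* Let $\mathcal B_N$ be the stack of $SL_2$-bundles on $C_N$ framed at $t=\infty$. It is smooth of dimension zero, with unipotent stabilizers. Restriction $\rho:\mathcal M_k\to\mathcal B_N$ is smooth. Indeed, the obstruction space is dual to $H^0(\operatorname{ad}E(Nj-1,-1))$, which vanishes because $E$ is trivial on a general vertical line.

Let $\mathcal S_N$ be the stack of such bundles together with a section $\eta$ of $E(-1)|_{C_1}$ that is nonzero on each reduced line. The connecting homomorphism identifies $H^0(C_1,E(-1))$ with $\ker q(B_1)$. Therefore
$$X_q=\mathcal M_k\times_{\mathcal B_N}\mathcal S_N.$$
By (3.1), the value of $\eta$ at $t=\infty$ is, up to order and sign, the pair
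$$g_u=q\cdot(u,(z-B_1)^{-1}x),\qquad g_v=q\cdot(v,(z-B_1)^{-1}x).$$

The map
$$\eta:H^1(C_1,\operatorname{ad}E(-1))\to H^1(C_1,E(-2))\tag{6.1}$$
is onto, because the cokernel of the underlying sheaf map has finite support. Hence $\mathcal S_N$ is smooth of dimension zero, $X_q$ is smooth of dimension $4k$, and $(g_u,g_v):X_q\to(\mathbb C[z]/q)^2$ is smooth.

*Step 2: large $j$.* The flow (3.3) with $h=cz^i$ changes $\psi$ by $-2c(v,B_1^ix)$. By Lemma 3.2(a), only the locus $g_v=0$ contributes. Its part where $\gcd(g_u,q)$ has degree $c$ has dimension at most $4k-j-c$.

Stratify further by the multiplicities of the roots of $q$ in the spectrum. The units of $\mathbb C[z]/q^k$ then act by (3.4) on the corresponding factor, and
$$\psi=-(x,x)-2\operatorname{Res}(g_u/q).$$
Lemma 3.2(b) gives $H_\psi^m(X_q;\Lambda)=0$ for $m>8k-3j$. So the union of the $X_q$ with $\deg q=j$ contributes only in degrees at most $8k-j$. This disposes of all $j>\delta$.

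It remains to prove the following, for fixed $j$ and arbitrary fixed $\delta$:
$$H_\psi^m(X_q;\Lambda)=0\quad\text{for }m\ge8k-\delta\text{ and }k\text{ large, uniformly in }q.\tag{6.2}$$
Letting $q$ vary then costs only $2j$ degrees.

*Step 3: vanishing on the local stack.* On a single line, the pairs $(E,\eta)$ with $E\cong\mathcal O(h)\oplus\mathcal O(-h)$ have codimension $(2h-1)-h=h-1$. So, without affecting (6.2), we may impose a bound $h\le h_0$ depending only on $\delta$. Our stacks are then of finite type, and $H_\psi^*$ is defined for them by means of $R\psi_!$.

The obstruction to extending $\eta$ to $C_2$ is the class $x|_{C_1}\in H^1(C_1,E(-1))$. Up to sign, $(x,x)$ is its Serre pairing with $\eta$. So $\psi$ descends to $\mathcal S_2$.

The extensions of $E|_{C_1}$ to $C_2$ form an affine space over $H^1(C_1,\operatorname{ad}E(-1))$. Changing the extension changes the obstruction through (6.1), followed by the surjection onto $H^1(C_1,E(-1))$. Since $\eta\ne0$, the function $\psi$ is affine and nonconstant on each fibre of $\mathcal S_2\to\mathcal S_1$. The fibres of $\mathcal S_N\to\mathcal S_2$ are contractible. Thus
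$$H_\psi^*(\mathcal S_N;\mathcal L)=0\tag{6.3}$$
for $N\ge2$ and every local system $\mathcal L$.

*Step 4: the fibres of $\rho$.* Take $N>4k$. For $E,E'\in\mathcal M_k$, the first direct image of $\mathcal Hom(E,E')(0,-1)$ on the $z$-line has length $4k$. It contains the obstruction to a framed isomorphism near the roots of $q$. If $E$ and $E'$ are isomorphic on $C_N$, that obstruction is divisible by $q^N$, so it vanishes.

Let $\ell$ be the total order of contact of a point of $\mathcal B_N$ with the divisor of nontrivial bundles. If $\ell\le k$, extending the jet to small discs and gluing represents the point by some $E_0\in\mathcal M_\ell$. By the previous paragraph, the fibre of $\rho$ is a bundle with unipotent structure group over $\mathcal M_{k-\ell}(U)$, where $U=\{q\ne0\}$.

Remove small closed discs about the roots of $q$ to obtain $U_0\subset U$. For $E_1$ near $E_0$, multiplication by $E_1$ maps $\mathcal M_{k-\ell}(U_0)$ to the fibre over $\rho(E_1)$. Up to homotopy, this map is a composite of stabilizations at the punctures. By Lemma 4.1, it is a homology isomorphism in degrees below $k-\ell$.

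Now $\mathcal M_\ell\to\mathcal B_N$ is a smooth chart, and the stalks of $R^{8k-i}\rho_!\Lambda$ are the groups $H_i$ of the fibres. So this sheaf is locally constant where $\ell<k-i$.

Jets with contact of order greater than $\ell_0$ with a fixed hypersurface have codimension tending to infinity with $\ell_0$. The fibres of $\mathcal S_N\to\mathcal B_N$ have dimension at most $jh_0$. So we may choose $\ell_0$ such that $\{\ell>\ell_0\}$ has codimension greater than $\delta+2$ in $\mathcal S_N$. This choice depends only on $\delta$ and on the multiplicities of the roots of $q$.

Let $k>\ell_0+\delta$. The sheaves $R^{8k-i}\rho_!\Lambda$ with $i\le\delta$ are local systems off that locus, and these local systems extend across it. The Leray spectral sequence and (6.3) now give (6.2). ∎

## 7. Sharpness

We prove the second assertion of Theorem A using weights in rational cohomology. Put $n=\lceil2k/3\rceil+1$. We must show that the lift is not $(4n-1)$-connected.

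Let $\overline{\mathcal M}_k\supset\mathcal M_k$ be the smooth moduli space of framed torsion-free sheaves of rank two on $\mathbb P^2$. Let $\mathrm{Quot}_k$ be the scheme of length $k$ quotients of $\mathcal O_{\mathbb C^2}^2$. Write $\mathbb L$ for the class of the affine line. By [NY] and [Y, Mo],
$$\sum_k[\overline{\mathcal M}_k]x^k=\prod_{i\ge1}\frac1{(1-\mathbb L^{2i+1}x^i)(1-\mathbb L^{2i+2}x^i)},$$
$$\sum_k[\mathrm{Quot}_k]x^k=\prod_{i\ge1}\frac1{(1-\mathbb L^{2i}x^i)(1-\mathbb L^{2i+1}x^i)}.$$
Stratifying by the double dual shows that the ratio of these series is $\sum[\mathcal M_k]x^k$. With $s=\mathbb L^{-2}x$, Euler's identity gives
$$\sum_k[\mathcal M_k]\,\mathbb L^{-4k}x^k=\prod_{i\ge1}\frac{1-s^i}{1-xs^{i-1}}=\sum_{a\ge0}x^a\prod_{i>a}(1-s^i).$$

Let $\chi$ be the Euler characteristic of the weight $4n$ part of $H^*(\mathcal M_k;\mathbb Q)$. For $k\le2$ we have $n>k$, so $\chi=0$. For $k\ge3$, Poincaré duality shows that $\chi$ is the coefficient of $s^n$ in $\prod_{i>k-n}(1-s^i)$. Among the partitions of $n$ into distinct parts greater than $k-n$, one has a single part, at least one has two parts, and none has more. In all cases, therefore,
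$$\chi\ge0.\tag{7.1}$$

Since $\mathcal M_k$ is smooth, weight $4n$ does not occur in degrees above $4n$. In degree $4n$ it comes from $H^*(\overline{\mathcal M}_k;\mathbb Q)$, which is generated by the Chern classes of $V$ [MN]. On $\mathcal M_k$ these classes are pulled back from the rationally acyclic space $\Omega$. So weight $4n$ does not occur in degree $4n$ either.

For large $N$ and in the degrees concerned, $H^*(P_N/O(k);\mathbb Q)$ restricts isomorphically to the monodromy invariants in $H^*(O(N)/O(k);\mathbb Q)$. These invariants form an exterior algebra on classes of degree $4i-1$ and weight $4i$, for $i>k/2$. Products begin in degree at least $4k+6>4n-1$. So in degrees below $4n$, weight $4n$ occurs exactly once, in degree $4n-1$.

Suppose that the algebraic map $\mathcal M_k\to P_N/O(k)$ were $(4n-1)$-connected. On cohomology it would be bijective below degree $4n-1$ and injective in that degree. The weight $4n$ part of $H^*(\mathcal M_k;\mathbb Q)$ would then be nonzero and concentrated in degree $4n-1$. This contradicts (7.1), and completes the proof of Theorem A. ∎
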